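\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\imm}{\mathrm{imm}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cK}{\mathcal K}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Motion planning in lens spaces]{Motion planning in lens spaces, stable Euler classes, and the nilpotence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farber and Grant used cohomology classes of weight two to compute the topological complexity of the lens space $L_m^{2n+1}$ when $m$ does not divide $\binom{2n}{n}$. For fixed $m$, such $n$ have density zero. We prove that for every $m\ge2$ and almost all $n$,
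$$\TC(L_m^{2n+1})=4n-(p^2-1+o(1))\log_pn,$$
where $p$ is the least prime factor of $m$. For prime $m$ we give a formula valid for all $n$, up to an error $o(\log n)$ in the argument and in the value. As an application, the immersion dimension of $\RP^N$ is $2N-(3+o(1))\log_2N$ for almost all $N$. Thus Davis's nonimmersion theorem is asymptotically sharp.
\end{abstract}

\maketitle

\section{Introduction}

A motion planner for a system with configuration space $X$ assigns to each pair of points of $X$ a path joining them. The topological complexity $\TC(X)$ of Farber \cite{Far} is the least number of open sets covering $X\times X$ on each of which this can be done continuously. It is the Schwarz genus \cite{Sch} of the path fibration $X^I\to X\times X$.

Farber and Grant \cite[Theorem 6]{FG} showed that suitable cohomology operations produce zero-divisors of weight two, which count twice in cup-length estimates for $\TC$. They applied this to a Bockstein class on the lens space $L_m^{2n+1}=S^{2n+1}/\Z_m$. Let $\alpha_p(n)$ be the exponent of the prime $p$ in $\binom{2n}{n}$. They proved that $\TC(L_m^{2n+1})\le4n+2$ always, with equality if $p^{\alpha_p(n)+1}$ divides $m$ for some $p$ \cite[Corollary 10, Theorem 12]{FG}.

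Stronger lower bounds have since been obtained from $K$-theory and Brown--Peterson theory \cite{GZ,GVW,Dav15,Min}. Upper bounds to match them have been missing. For $m=2$ the question is the immersion problem for real projective spaces \cite{FTY}. Write $\imm(\RP^N)$ for the least dimension of a Euclidean space in which $\RP^N$ immerses, and $\alpha(N)$ for the number of ones in the binary expansion of $N$. Milgram's immersions \cite{Mil} and Davis's nonimmersions \cite{Dav84} place $2N-\imm(\RP^N)$, for typical $N$, between about $\alpha(N)$ and about $6\alpha(N)$. Gonz\'alez, Velasco and Wilson \cite[\S1]{GVW} describe finding the true coefficient as a major open task.

In this paper we remove the divisibility hypothesis of Farber and Grant and find the second term of $\TC(L_m^{2n+1})$. For a prime power $m=p^r$ we prove
\begin{equation}\label{intro}
\TC(L_m^{2n+1})=4n+2-2(p^2-1)\alpha_p(n)+o(\alpha_p(n))+O(\rho_p(n)+1),
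\end{equation}
where $\rho_p(n)$ is the length of the longest run of digits $0$, or of digits $p-1$, in the base $p$ expansion of $2n$ (Theorem \ref{primepower}). This gives the formula of the abstract for every $m$ (Theorem \ref{almostall}). It also shows that the coefficient in the immersion problem is $6$ whenever the runs are short compared with $\alpha(N)$ (Corollary \ref{immersion}). The last term of (\ref{intro}) cannot be omitted. For prime $m$, Theorem \ref{alln} covers the integers with long runs as well.

In \S\ref{seceuler} we lift the class of weight two to stable cohomotopy, where its powers determine $\TC$ to within one. Lower bounds are proved in \S\ref{seclower}. The main work is the upper bound. In \S\ref{secdiv} we show that the relevant power is highly divisible by $p$. In \S\ref{secadams} we use Adams operations and the nilpotence theorem to show that the quotient has small order, so that the power vanishes. The applications are in \S\ref{seclens}, and the facts about binomial coefficients are in an appendix.

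{\em As in \cite{FG}, $\TC$ of a point is $1$. We write $\nu$ for the $p$-adic valuation. ``Almost all'' refers to a set of integers of natural density one.}

\section{A class of weight two in stable cohomotopy}\label{seceuler}

Let $\lambda_1,\lambda_2$ be the two projections of the torus $T=S^1\times S^1$, and let $\lambda_3=\lambda_1^{-1}\lambda_2$. Put $S=S^{2n+1}$ with $n\ge1$. For a closed subgroup $H\subset T$ put $Y_H=(S\times S)/H$, a space over $BH$. Then $Y_T=\CP^n\times\CP^n$, and $Y_G=L_m^{2n+1}\times L_m^{2n+1}$ for $G=\Z_m\times\Z_m$.

For a spectrum $E$, a virtual complex representation $V$ of $T$ and a space $Y$ over $BT$, we write $E^{V+j}(Y)$ for the group $E^j(Y^{-V})$ of the Thom spectrum. Let $\Sph$ be the sphere spectrum and $a_i\in\Sph^{\lambda_i}(BT)$ the stable Euler class of $\lambda_i$. We put
$$e_m(n,c)=a_3^c\in\Sph^{c\lambda_3}(Y_G).$$
Up to sign, the image of $a_3$ in $H^2(Y_G;\Z_m)$ is the zero-divisor of weight two used in \cite{FG}.

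The next lemma is essentially Gonz\'alez's description of $\TC$ by biequivariant maps \cite{Gon}. The comparison of joins is as in \cite{FGLO}.

\begin{lemma}\label{reduce} Let $c\ge1$.
\begin{enumerate}
\item[(a)] If $e_m(n,c)\ne0$, then $\TC(L_m^{2n+1})>2c$.
\item[(b)] If $e_m(n,c)=0$ and $c\ge n+2$, then $\TC(L_m^{2n+1})\le2c$.
\item[(c)] $e_m(n,c)=0$ if and only if $e_{p^r}(n,c)$ vanishes $p$-locally for each maximal prime power $p^r$ dividing $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lifting paths maps the path fibration to the $\Z_m$-covering of $Y_G$ defined by $\lambda_3$. A fibration has genus at most $2c$ if and only if its $2c$-fold fibrewise join has a section \cite{Sch}. There are equivariant maps in both directions between $S^{2c-1}$ and the $2c$-fold join of $\Z_m$. So the covering has genus at most $2c$ if and only if the bundle $c\lambda_3$ has a nowhere zero section. This proves (a).

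In (b) we have $\dim Y_G<2(2c-1)$. In this range the stable Euler class is the only obstruction to a nowhere zero section \cite[Part II, \S4]{CJ}. The map of fibres $\Omega L_m^{2n+1}\to\Z_m$ is $2n$-connected, so its $2c$-fold join is $(2n+2c-1)$-connected. Since $2n+2c-1\ge\dim Y_G$, the section lifts to the join of the path fibration.

For (c), the transfer shows that pull-back to the cover given by a Sylow $p$-subgroup of $G$ is $p$-locally injective. If $p\nmid m$, then $\lambda_3$ is trivial on this cover.
\end{proof}

From now until Theorem \ref{almostall} we fix $m=p^r$ and work $p$-locally. Let $x,y,z$ be the Euler classes of $\lambda_1,\lambda_2,\lambda_3$ in $P=\BP^*(BT)=\BP^*[[x,y]]$. Then $z$ is a unit multiple of $y-x$. Put
$$M=\BP^*(Y_T)=P/(x^{n+1},y^{n+1}),\qquad f=[p^r](x),\qquad g=[p^r](y),$$
so that $\BP^*(BG)=P/(f,g)$. Let $\cK$ be the Koszul complex of $f,g$ on $M$.

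The torus bundle $Y_G\to Y_T$ gives a spectral sequence of $P$-modules from $H_*(\cK)$ to $\BP^*(Y_G)$. The only possible differential goes from $H_2$ to $H_0$, and it vanishes by parity. Hence $\BP^*(Y_G)$ is filtered with quotients $H_0(\cK)$, $H_1(\cK)$, $H_2(\cK)$, and the image of $M$ is
\begin{equation}\label{H0}
H_0(\cK)=M/(f,g)\subset\BP^*(Y_G).
\end{equation}

\begin{definition}
Let $s(n,c)$ be the exponent of the largest power of $p$ dividing $(y-x)^c$ in $\Z[x,y]/(x^{n+1},y^{n+1})$. Thus
$$s(n,c)=\min\Big\{\nu\binom{k+l}{k}:\ k+l=c,\ 0\le k,l\le n\Big\}.$$
We set $s(n,c)=0$ for $c\le n$, and $s(n,c)=\infty$ for $c>2n$.
\end{definition}

The function $s$ is non-increasing in $n$ and non-decreasing in $c$, and $s(n,2n)=\alpha_p(n)$. Lemma \ref{carries} gives a closed formula for it.

\section{Lower bounds from formal groups}\label{seclower}

The use of $\BP$ in this section follows Astey \cite{Ast} and Davis \cite{Dav84} for $p=2$, and Minowa \cite{Min} for odd $p$. We give a short proof of the form of the bound that we need.

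\begin{prop}\label{lower}
Let $t\ge1$, $c\ge1$ and $A=(p-1)t$. Suppose that
$$c+(p^2-1)t+p-2\le2n\qquad\text{and}\qquad s(n-A,c+A)\le t-\log_pA.$$
Then $e_{p^r}(n,c)\ne0$ for every $r\ge1$.
\end{prop}

\begin{proof}
Passing to a cover, we may assume $r=1$. Take the universal deformation of a height two formal group over $\mathbf F_p$, with a $p$-typical coordinate. Let $\mathcal O$ be the ring classifying its level $p$ structures, with universal basis $x,y$. By Drinfeld \cite[Proposition 4.3]{Dr}, $\mathcal O$ is a complete regular local ring with regular parameters $x,y$. Over $\mathcal O$, the series $[p](X)$ is a unit multiple of the monic polynomial whose roots are the $p^2$ points $[i](x)-_F[j](y)$.

In a $p$-typical coordinate, $[\zeta](X)=\zeta X$ whenever $\zeta^{p-1}=1$. Comparing coefficients of $X$ therefore gives $p=u\delta^{p-1}$, where $u$ is a unit and $\delta=x^py-xy^p$. Hence $\mathcal O=\Z_p[[x,y]]/(p-u\delta^{p-1})$. By (\ref{H0}) it suffices to show that $(y-x)^c$ is not a multiple of $p-u\delta^{p-1}$ in $M_0=\Z_p[x,y]/(x^{n+1},y^{n+1})$.

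We claim that $\delta^A(y-x)^c$ is not divisible by $p^{t+1}$ in $M_0$. Up to sign this element is $(xy)^A(y-x)^{c+A}w^A$, where $w=(y^{p-1}-x^{p-1})/(y-x)$. Set $y=1$. The monomials that survive in $M_0$ correspond to the coefficients of $x^i$ in $(1-x)^{c+A}w^A$ with
$$c+A+(p-2)A-(n-A)\le i\le n-A.$$
There are $2n-c-(p^2-1)t+1\ge p-1$ such $i$. Suppose all these coefficients are divisible by $p^{t+1}$. Applying Lemma \ref{window} to each block of $p-1$ of them gives $s(n-A,c+A)\ge t+1-\log_pA$, contrary to hypothesis.

Now let $j$ be least such that $\delta^{(p-1)j}(y-x)^c$ is not divisible by $p^{j+1}$. Then $h=p^{-j}\delta^{(p-1)j}(y-x)^c$ is a homogeneous element of $M_0$ not divisible by $p$. Replacing $p$ by $u\delta^{p-1}$ a total of $j$ times gives $(y-x)^c\equiv u^jh$ modulo $p-u\delta^{p-1}$. If $h=(p-u\delta^{p-1})h'$, then the terms of lowest degree show that $p$ divides $h$. This is a contradiction.
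\end{proof}

\section{Divisibility of the Euler class}\label{secdiv}

Let $D\ge2$, and let $K\ge8$ be a power of $2$. Put $R=\tau_{\le D}\Sph_{(p)}$ and $R_K=R\wedge\Sph/p^K$. We use Burklund's theorem that the spectra $\Sph/p^{2j}$, $j\ge4$, form a tower of $E_3$-rings \cite[Theorem 1.5, with $v=p^2$]{Bu2}. Thus $R_K$ is an $E_3$-ring in which $p^K=0$, with homotopy in degrees $0,\dots,D+1$. We call a class in $R_K$-cohomology {\em integral} if it comes from $R$-cohomology.

Call a cyclic subgroup $C\subset G$ {\em generic} if $\lambda_1,\lambda_2,\lambda_3$ are all faithful on $C$. If $\lambda_i$ is faithful on $C$, then $\lambda_j=\lambda_i^k$ on $C$ for some $k\ge1$. The $k$-th power map of representation spheres then gives a class
\begin{equation}\label{power}
\varphi\in\Sph^{\lambda_j-\lambda_i}(BC)\quad\text{of degree $k$, with}\quad a_j=\varphi\,a_i.
\end{equation}

The next lemma is a form of James periodicity with coefficients modulo $p^K$. The point is that the exponent of the period grows only logarithmically with $D$.

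\begin{lemma}\label{period}
There are powers $q\mid Q$ of $p$, with $K(D+2)\le Q$ and $\log_pQ=O(K+\log D)$, and classes $u_i\in R_K^{q(\lambda_3-\lambda_i)}(BT)$ for $i=1,2$, such that
\begin{equation}\label{additive}
a_3^Q=(a_2^qu_2-a_1^qu_1)^{Q/q}\quad\text{in }R_K^{Q\lambda_3}(BT).
\end{equation}
The restrictions of $u_1,u_2$ to $BC$ are integral for every generic $C$.
\end{lemma}

\begin{proof}
Start with the Thom class of $\lambda_3-\lambda_i$ in $H\Z/p^8$. We lift powers of it, first to $R_8$ and then to $R_K$.

The map $\tau_{<2j}R_8\to\tau_{<j}R_8$ is a square-zero extension \cite[\S7.4.1]{Lur}. So the obstruction to lifting along it is a derivation, with values in groups killed by $p^8$, and $p^8$-th powers lift. After $\lceil\log_2(D+2)\rceil$ such steps we reach $R_8$.

The obstruction to lifting from $R_k$ to $R_{2k}$ is the mod $p^k$ Bockstein $\bar\beta$. For classes of even degree we have (compare \cite{AT})
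$$\bar\beta(uv)=\bar\beta(u)v+u\bar\beta(v)+\kappa\eta\,\bar\beta(u)\bar\beta(v),$$
where $\eta$ is the Hopf class and $\kappa\in\{0,1\}$ is a constant. Indeed, the failure of the Leibniz rule is a map $\Sph/p^k\wedge\Sph/p^k\to\Sigma\Sph/p^k$ which is null on both axes. It therefore factors through the top cell, and $\pi_1(\Sph/p^k)$ is generated by $\eta$.

For odd $p$ we have $\eta=0$, so $p^k$-th powers lift. For $p=2$, the classes $d_j=\bar\beta(u^{2^j})$ satisfy $d_{j+1}=2u^{2^j}d_j+\kappa\eta d_j^2$. Since $2\eta=0=\eta^4$, we get $\eta d_j^2=0$ for $j\ge2$, and so $d_{k+2}=0$. In both cases $p^{k+2}$-th powers lift. Taking $k=8,16,\dots,K/2$, we obtain lifts $u_i'\in R_K^{q_0(\lambda_3-\lambda_i)}(BT)$ of Thom classes, where $q_0$ is a power of $p$ and $\log_pq_0=O(K+\log D)$.

A product of $D+2$ classes which vanish in $H\Z/p^K$-cohomology is zero, because $\tau_{\ge D+2}R_K=0$. Hence
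\begin{equation}\label{nil}
\epsilon^{K(D+2)}=0\quad\text{if the image of $\epsilon$ in $H\Z/p^K$-cohomology is divisible by $p$.}
\end{equation}
Let $w$ be the least power of $p$ with $w\ge p^KK(D+2)$. Then $p^K$ divides $\binom wi$ for $0<i<K(D+2)$. So $(v+\epsilon)^w=v^w$ for every $\epsilon$ as in (\ref{nil}) and every $v$ of the same degree.

Put $q=q_0w$, $u_i=(u_i')^w$ and $Q=qw$. The classes $a_3^q$ and $a_2^qu_2-a_1^qu_1$ agree in mod $p$ cohomology, and $BT$ has torsion-free cohomology. Raising both to the power $w$ gives (\ref{additive}).

On a generic $C$, (\ref{power}) gives an integral class $\varphi$ of degree prime to $p$ in the same group as $u_i'$. For a suitable integer $k$, the class $u_i'-k\varphi$ vanishes in $H^0(BC;\Z/p^K)$. Hence $u_i=(k\varphi)^w$ on $BC$.
\end{proof}

Put $\sigma=1$ if $r=1$, and $\sigma=Q$ if $r>1$.

\begin{prop}\label{divide}
Suppose that $4n+2-2c\le D$ and
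\begin{equation}\label{divhyp}
s(n+\sigma,c-\sigma)\ge K+\log_pQ.
\end{equation}
Then there is $\xi\in\Sph^{c\lambda_3}(Y_T)$ such that $p^K\xi=a_3^c$ and $\xi$ restricts to zero on $Y_C$ for every cyclic $C\subset G$.
\end{prop}

\begin{proof}
The spaces $Y_H$ have dimension at most $2c+D$, so we may replace $\Sph$ by $R$. Note that (\ref{divhyp}) forces $c\ge n+2$.

Let $c'=Q\fl{(c-\sigma)/Q}$ and expand $a_3^{c'}$ using (\ref{additive}). The term containing $a_1^{qi}a_2^{c'-qi}$ has coefficient $\pm\binom{c'/q}{i}$, whose valuation is that of $\binom{c'}{qi}$. By Lemma \ref{carries}(a) and (\ref{divhyp}) we have $s(n+\sigma,c')\ge K$. So the terms in which both exponents are at most $n+\sigma$ vanish. Multiplying by $a_3^{c-c'}$ gives
\begin{equation}\label{split}
a_3^c=a_1^{n+1}F_1+a_2^{n+1}F_2\quad\text{in }R_K^{c\lambda_3}(BT).
\end{equation}
Here $F_i$ is $(a_ia_3)^\sigma$ times an integer polynomial in $a_1,a_2,a_3,u_1,u_2$.

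The bundle $(n+1)\lambda_i$ has a tautological nowhere zero section over $Y_T$, for $i=1,2$. So $a_i^{n+1}$ lifts to an integral class of the pair $(BT,Y_T)$, and the right side of (\ref{split}) defines a class $F\in R_K^{c\lambda_3}(BT,Y_T)$. Let $\beta\colon R_K\to\Sigma R$ be the Bockstein and $\partial$ the coboundary of the pair. Then there is $\xi\in R^{c\lambda_3}(Y_T)$ with
$$p^K\xi=a_3^c,\qquad \partial\xi=\pm\beta F=\pm(a_1^{n+1}\beta F_1+a_2^{n+1}\beta F_2).$$
To see this, let $J\to A\to B$ be the cofibre sequence of twisted $R$-cochain spectra of $(BT,Y_T)$, $BT$ and $Y_T$. The classes $a_3^c\in\pi_0A$ and $F\in\pi_0(J/p^K)$ agree in $A/p^K$. Together they lift to the fibre of $A\to B/p^K$. We take $\xi$ to be the image in the fibre of $B\to B/p^K$, which is $B$.

Let $C\subset G$ be a maximal cyclic subgroup. One of $\lambda_1,\lambda_2$ is faithful on $C$, and by symmetry we may assume that $\lambda_1$ is. Let $S/C$ be the quotient for the action through $\lambda_1$. It has dimension $2n+1<2c$, so
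\begin{equation}\label{small}
R^{c\lambda_3}(S/C)=0.
\end{equation}

We claim that $\beta F_1=\beta F_2=0$ on $BC$. If $C$ is generic, then $F_1$ and $F_2$ are integral on $BC$ and the claim follows. Otherwise $\lambda_j$ is not faithful for $j=2$ or $j=3$, and then $a_j^\sigma=0$ in the $R_K$-cohomology of $BC$. For $r=1$ this holds because $\lambda_j$ is trivial on $C$. For $r>1$ it follows from (\ref{power}) and (\ref{nil}), since $p$ divides the degree of $\varphi$. Thus $F_2=0$ on $BC$, and (\ref{split}) gives $a_1^{n+1}\beta F_1=0$. The Gysin sequence of $S/C\to BC$ and (\ref{small}) now give $\beta F_1=0$.

It follows that $\partial\xi$ vanishes on $(BC,Y_C)$, so the restriction of $\xi$ to $Y_C$ comes from $BC$. The map $Y_C\to BC$ factors through $S/C$, so this restriction is zero by (\ref{small}).
\end{proof}

\section{Euler classes and Adams operations}\label{secadams}

By Artin's induction theorem, the Burnside ring of $G$ contains an element
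$$b=p^{2r}-\sum_{C\text{ cyclic}}n_C[G/C],\qquad n_C\in\Z,$$
which restricts to zero on every cyclic subgroup. Thus $b^2=p^{2r}b$. This element defines a class in $\Sph^0(BG)$, and so acts on the twisted cohomology of $Y_G$. Here $[G/C]$ acts as restriction to $Y_C$ followed by transfer. We also write $b$ for the image in $\BP^0(BG)$, and for a lift of it to $P$.

For a character $\chi$ let $e(\chi)$ be its $\BP$ Euler class. For $C\subset G$, the ring $\BP^*(BC)$ is the quotient of $\BP^*(BG)$ by the $e(\chi)$ with $\chi|_C=1$. In particular, $e(\chi)$ divides $b$ in $\BP^*(BG)$ whenever $\ker\chi$ is cyclic.

\begin{lemma}\label{relations}
There are integers $N,k\ge1$ and elements $q_0,q_1\in P$, depending only on $G$, such that $b^Nq_0,b^Nq_1\in(f,g)$ and:
\begin{enumerate}
\item[(a)] $q_1$ is congruent to a power of $v_1$ modulo $(x,y)$;
\item[(b)] $q_0=\prod_{j=1}^k(p-\theta_j)$ with $\theta_j\in(x,y)^{p^2-1}$;
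\item[(c)] if $r=1$, then $q_0=p-\theta$ with $\theta\in(xy(y-x))^{p-1}(x,y)^{(p-1)(p-2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $v_1$ to be the coefficient of $X^p$ in $[p](X)$. Lift the characters of $G$ to $T$. For each list $\chi_1=1,\chi_2,\dots,\chi_{p^2}$ of them, divide $[p](X)$ by $\prod_j(X-e(\chi_j))$. In the remainder, the coefficient of $X$ has the form $p-\theta$, where $\theta$ is a multiple of $\prod_{j\ge2}e(\chi_j)$. The coefficient of $X^p$ is congruent to $v_1$ modulo $(x,y)$. Let $q_0'$ and $q_1'$ be the products of these two coefficients over all lists.

Let $\mathfrak p$ be a prime ideal of $P/(f,g)$. The difference $e(\chi)-e(\chi')$ is a unit multiple of $e(\chi/\chi')$. So $H=\{\chi:e(\chi)\in\mathfrak p\}$ is a subgroup of the dual group $\widehat G$, and distinct cosets of $H$ have distinct Euler classes modulo $\mathfrak p$.

If $\widehat G/H$ is cyclic, then $b\in\mathfrak p$, since $b$ vanishes on the cyclic subgroup annihilated by $H$. Otherwise $\widehat G/H$ has $p^2$ elements killed by $p$. Their Euler classes are distinct roots of $[p](X)$ modulo $\mathfrak p$, so the corresponding remainder vanishes modulo $\mathfrak p$. In both cases $bq_0',bq_1'\in\mathfrak p$. Hence these two elements are nilpotent, and suitable powers of $q_0',q_1'$ satisfy (a) and (b).

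If $r=1$, use the list of all characters, with the powers of $\lambda_i$ lifted to powers of $\lambda_i$. Then $\theta$ has the form stated in (c). In $P/(f,g)$ the remainder vanishes at each $e(\chi_j)$, so its coefficients are killed by the Vandermonde determinant of the $e(\chi_j)$. Each factor of this determinant divides $b$. So a power of $b$ kills $p-\theta$.
\end{proof}

We need the following form of the nilpotence theorem \cite{DHS}, due to Hopkins and Smith; see \cite{Mat} and \cite[Appendix B]{BHS}.

\smallskip
{\em There is a function $\phi(D)=o(D)$, with $\phi\ge1$, such that for every connective $p$-local spectrum $X$, each element of $\pi_DX$ of Adams--Novikov filtration at least $\phi(D)$ is zero.}
\smallskip

Burklund \cite[\S2]{Bu1} combined this with Adams operations to bound the torsion in the stable stems. The next proof adapts his argument.

\begin{prop}\label{exponent}
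There is a constant $B$, depending only on $G$, with the following property. If $4n+2-2c\le D$ and $\xi\in\Sph^{c\lambda_3}(Y_G)$ has zero image in $\BP$-cohomology, then $p^{B\phi(D)}b\,\xi=0$.
\end{prop}

\begin{proof}
We first show that $b^{2N}$ kills $H_1(\cK)$ and $b^N$ kills $H_2(\cK)$. The terms of $\cK$ are free over $\BP^*$, and $x,y$ act nilpotently on them. So $q_0$ acts invertibly on $\cK[1/p]$, and $q_1$ acts invertibly on $v_1^{-1}\cK/p^\infty$. The ideal $(f,g)$ kills Koszul homology, so $b^N$ kills the homology of both complexes. Now use the inclusions
$$H_2(\cK)\subset H_2(\cK[1/p]),\qquad H_2(\cK/p^\infty)\subset H_2(v_1^{-1}\cK/p^\infty)$$
and the exact sequence $H_2(\cK/p^\infty)\to H_1(\cK)\to H_1(\cK[1/p])$.

Let $X$ be the Spanier--Whitehead dual of $Y_G^{-c\lambda_3}$. Then $\Sigma^DX$ is connective, $\xi\in\pi_0X$, and $\BP_*X=\BP^{-*}(Y_G)\cdot U$, where $U$ is the Thom class of $-c\lambda_3$. By what we have just shown, $b^{3N+1}$ maps $\BP_*X$ into
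$$M'=b\,H_0(\cK)\cdot U.$$
This is a subcomodule, since it is the image of a map induced by a map of spectra. It is concentrated in even degrees.

Put $\ell=1+p^r$. The automorphism $[\ell]$ of formal groups commutes with all isomorphisms. It therefore defines a natural automorphism $\Psi$ of even $\BP_*\BP$-comodules. In degree $2j$, $\Psi$ is $\ell^{-j}$ times the stable Adams operation $\psi^\ell$. It is $\BP_*$-linear, and
$$\Psi(x)=[\ell](x),\qquad\Psi(y)=[\ell](y),\qquad\Psi(U)=\big([\ell](z)/z\big)^{-c}\,U.$$
In $\BP^*(BG)$ the series $[\ell]$ fixes $x$, $y$ and $z$. Also $z$ divides $b$, so $b\cdot[\ell](z)/z=b$. Hence $\Psi$ is the identity on $M'$.

On $\Sigma^{2j}\BP_*$ the automorphism $\Psi$ is multiplication by $\ell^{-j}$. By naturality, $\ell^j-1$ kills $\Ext^{*,2j}(\BP_*,M')$. The groups of odd internal degree vanish. Therefore $(\ell^j-1)b^{3N+1}$ kills the term $E_2^{j,j}$ of the Adams--Novikov spectral sequence of $X$ for each $j\ge1$. So this operator carries elements of $\pi_0X$ of filtration at least $j$ to elements of filtration at least $j+1$.

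Since $\xi$ has filtration at least $1$, it is killed by $\prod_{j=1}^{\phi(D)}(\ell^j-1)b^{3N+1}$. Finally, $\nu(\ell^j-1)\le r+1+\nu(j)$ and $b^2=p^{2r}b$. So we may take $B=r+2+2r(3N+1)$.
\end{proof}

The main result of this section is the following vanishing theorem. In it $K$ is a power of $2$, and $Q,\sigma$ are the numbers attached to $K$ and $D$ in \S\ref{secdiv}.

\begin{thm}\label{vanish}
Let $m=p^r$ and $\eta>0$. Let $D$ be sufficiently large in terms of $m$ and $\eta$, and let $K\ge\eta D$. Suppose that $4n+2-2c\le D$, that {\rm(\ref{divhyp})} holds, and that one of the following holds:
\begin{enumerate}
\item[(i)] $s(n,c)\ge K+k+(2n-c)/(p^2-1)$, with $k$ as in Lemma \ref{relations};
\item[(ii)] $r=1$, and $s\big(n-(p-1)t,\,c+(p-1)t\big)>K+t$ for every $t\ge0$ such that $c+(p^2-1)t\le2n$.
\end{enumerate}
Then $e_m(n,c)=0$, and $\TC(L_m^{2n+1})\le2c$.
\end{thm}

\begin{proof}
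Take $\xi$ as in Proposition \ref{divide}. Since $M$ is torsion-free, the image of $\xi$ in $M$ is $\zeta=p^{-K}z^c$. We claim that $\zeta\in q_0M$. We may assume $c\le2n$, as otherwise $\zeta=0$.

In case (i), put $\mathfrak a=(x,y)^{p^2-1}$. Lemma \ref{relations}(b) and induction give
$$p^t\in\sum_{i<k}p^i\mathfrak a^{t-i}+(q_0)\subset\mathfrak a^{t-k+1}+(q_0)\qquad(t\ge k).$$
Take $t=s(n,c)-K$, so that $\zeta\in p^t(x,y)^cM$. Then $c+(p^2-1)(t-k+1)>2n$. Since $(x,y)^{2n+1}M=0$, the claim follows.

In case (ii), Lemma \ref{relations}(c) shows that $\theta^tz^c$ is a multiple of
$$(xy)^{(p-1)t}(y-x)^{c+(p-1)t}$$
and lies in $(x,y)^{c+(p^2-1)t}$. Hence $\theta^tz^c\in p^{K+t+1}M$ for all $t\ge0$. Put $\zeta_t=p^{-K-t}\theta^tz^c$. Then $\zeta_t-\zeta_{t+1}=(p-\theta)\,\zeta_t/p$, and $\zeta_t=0$ for large $t$. Summing over $t$ proves the claim.

Now pull $\xi$ back to $Y_G$. By the claim and Lemma \ref{relations}, $b^N\xi$ has zero image in $\BP$-cohomology. So $p^{B\phi(D)}b^{N+1}\xi=0$ by Proposition \ref{exponent}. Since $\xi$ vanishes on every $Y_C$, we have $b\xi=p^{2r}\xi$. Hence $p^{B\phi(D)+2r(N+1)}\xi=0$. For large $D$ this exponent is at most $K$, and so $e_m(n,c)=p^K\xi=0$. The last assertion follows from Lemma \ref{reduce}.
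\end{proof}

\section{Topological complexity of lens spaces}\label{seclens}

We now compare Proposition \ref{lower} with Theorem \ref{vanish}. Recall that $\rho_p(n)$ is the length of the longest run of digits $0$, or of digits $p-1$, in the base $p$ expansion of $2n$.

\begin{thm}\label{primepower}
Let $m=p^r$ and $\varepsilon>0$. There is a constant $C$ such that for all $n\ge1$,
$$\big|\,4n+2-\TC(L_m^{2n+1})-2(p^2-1)\alpha_p(n)\,\big|\le\varepsilon\,\alpha_p(n)+C(\rho_p(n)+1).$$
\end{thm}

\begin{proof}
Write $\alpha=\alpha_p(n)$ and $\rho=\rho_p(n)$. Both are $O(\log n)$. We may assume that $n$ is large and $\varepsilon<1$.

For the lower bound, choose $t=\alpha+\rho+O(\log(\alpha+\rho+2))$ such that
$$t-\log_p((p-1)t)\ge\alpha+\rho+\mu,$$
where $\mu$ is least with $p^\mu>2p^2t$. Put $c=2n-(p^2-1)t-p+2$. By Lemma \ref{carries}(b), Proposition \ref{lower} applies. Thus
$$\TC(L_m^{2n+1})\ge4n-2(p^2-1)(\alpha+\rho)-O(\log(\alpha+\rho+2)).$$

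For the upper bound it suffices, after rescaling $\varepsilon$, to prove
$$\TC(L_m^{2n+1})\le4n+2-2(p^2-1)(\alpha-\rho-\varepsilon\alpha)$$
for large $\alpha$; bounded $\alpha$ are covered by the inequality $\TC\le4n+2$ of \cite{FG}. That inequality also lets us assume $\alpha-\rho\ge\varepsilon\alpha$. Put
$$d=\fl{(p^2-1)(\alpha-\rho-\varepsilon\alpha)},\qquad c=2n-d,\qquad D=2p^2\alpha.$$
Let $K$ be a power of $2$ between $\eta D$ and $2\eta D$. If $\eta$ is small enough in terms of $\varepsilon$ and $p$, then for large $\alpha$ we have $K+\log_pQ\le\varepsilon\alpha/8$. So there is an integer $\mu\le\varepsilon\alpha/4$ with $p^\mu>2Q+d$, and $p^\mu\le p^\alpha\le2n$. Lemma \ref{carries}(b) gives
$$s(n,c)\ge s(n+\sigma,c-\sigma)\ge\alpha-\rho-\frac{\varepsilon\alpha}{4}\ge\frac d{p^2-1}+\frac{3\varepsilon\alpha}{4}.$$
Hence (\ref{divhyp}) and condition (i) of Theorem \ref{vanish} hold, and $\TC(L_m^{2n+1})\le4n-2d$.
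\end{proof}

\begin{thm}\label{almostall}
Let $m\ge2$ be an integer with least prime factor $p$. For almost all $n$,
$$\TC(L_m^{2n+1})=4n-(p^2-1+o(1))\log_pn.$$
\end{thm}

\begin{proof}
For prime powers this follows from Theorem \ref{primepower} and Lemma \ref{carries}(c). In general, let $c_m$ be the largest $c$ with $e_m(n,c)\ne0$. By Lemma \ref{reduce}(c), $c_m$ is the maximum of the $c_{p^r}$ over the maximal prime powers $p^r$ dividing $m$. For large $n$ each of these exceeds $n$, by the first half of the preceding proof. So $2c_m+1\le\TC(L_m^{2n+1})\le2c_m+2$, and likewise for each $p^r$. It remains to note that $(p^2-1)/\log p$ increases with $p$.
\end{proof}

\begin{cor}\label{immersion}
Let $\rho(N)$ be the length of the longest run of equal binary digits of $N$. For each $\varepsilon>0$ there is a constant $C$ such that for all $N\ge2$,
$$\big|\,2N-\imm(\RP^N)-6\alpha(N)\,\big|\le\varepsilon\,\alpha(N)+C\rho(N).$$
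In particular, $\imm(\RP^N)=2N-(3+o(1))\log_2N$ for almost all $N$.
\end{cor}

\begin{proof}
By \cite{FTY}, $\imm(\RP^N)=\TC(\RP^N)-1$ for $N\ne1,3,7$. For $N=2n+1$ we have $\RP^N=L_2^{2n+1}$ and $\alpha_2(n)=\alpha(N)-1$, so Theorems \ref{primepower} and \ref{almostall} apply. For even $N$, use that $\imm(\RP^N)$ is non-decreasing in $N$, together with $|\alpha(N\pm1)-\alpha(N)|\le\rho(N)$ and $\rho(N\pm1)\le\rho(N)+1$.
\end{proof}

To treat integers with long runs of digits we need one more function.

\begin{definition}
Let $h_p(n)$ be the largest integer $c$ for which there is $t\ge0$ with
\begin{equation}\label{witness}
c+(p^2-1)t\le2n\qquad\text{and}\qquad s\big(n-(p-1)t,\,c+(p-1)t\big)\le t.
\end{equation}
\end{definition}

For $t=0$, (\ref{witness}) is the hypothesis of the lower bound of Farber and Grant \cite[Theorem 11]{FG} for $m=p$. The function $h_p$ is non-decreasing, and it can be computed from Lemma \ref{carries}(a). Taking $t=\fl{\log_p2n}$ shows that $2n-h_p(n)=O(\log n)$.

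\begin{thm}\label{alln}
Let $p$ be a prime and $\varepsilon>0$. For every sufficiently large $n$, with $E=\lceil\varepsilon\log n\rceil$,
$$2h_p(n-E)-E\ \le\ \TC(L_p^{2n+1})\ \le\ 2h_p(n+E)+E.$$
\end{thm}

\begin{proof}
Let $c_0=h_p(n-E)$, with (\ref{witness}) satisfied by $t_0$. Then $t_0=O(\log n)$. Choose a positive integer $j=O(\log\log n)$ with $j\ge\log_p((p-1)(t_0+j))$. Put
$$t=t_0+j,\qquad n_1=n-E+(p-1)j,\qquad c=c_0-(p-1)^2j-p+2.$$
These satisfy the hypotheses of Proposition \ref{lower}, so $e_p(n_1,c)\ne0$. For large $n$ we have $n_1\le n$, and hence $e_p(n,c)\ne0$. Lemma \ref{reduce}(a) gives the lower bound.

For the upper bound put $c=h_p(n+E)+\fl{E/2}$. We may assume $c\le2n$. We have $4n+2-2c\le D$, where $D$ is a fixed multiple of $\log n$, rounded up. Take $K$ between $\eta D$ and $2\eta D$, with $\eta$ so small that $K'=K+\log_pQ\le E/(4p^2)$ for large $n$.

Suppose (\ref{divhyp}) fails, that is, $s(n+1,c-1)<K'$. Then (\ref{witness}), with $t=K'$, shows that
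$$h_p\big(n+1+(p-1)K'\big)\ge c-1-(p^2-1)K'.$$
Suppose condition (ii) of Theorem \ref{vanish} fails at some $t$. Then (\ref{witness}), with $K+t$ in place of $t$, shows that
$$h_p\big(n+(p-1)K\big)\ge c-(p-1)^2K.$$
For large $n$, either inequality contradicts the choice of $c$, because $h_p$ is non-decreasing. So Theorem \ref{vanish} gives $\TC(L_p^{2n+1})\le2c$.
\end{proof}

\begin{remark}
Neither the term $\rho_p(n)$ in Theorem \ref{primepower} nor the shift of $n$ in Theorem \ref{alln} can be omitted. For $n=2^k-1$, James's nonimmersion theorem \cite{Jam} gives $\TC(L_2^{2n+1})\ge4n-2k-O(1)$. On the other hand $\alpha_2(n)=k$, and Lemma \ref{carries}(a) gives $2h_2(n)=4n-6k+O(\log k)$.
\end{remark}

\begin{remark}
For $p=2$, the lower bound in Theorem \ref{primepower} is a consequence of Davis's theorem \cite{Dav84} that $\RP^{2(k+\alpha(k)-1)}$ does not immerse in $\mathbf R^{4k-2\alpha(k)}$. For odd $p$, Minowa \cite[Theorem 1.1]{Min} recently proved an explicit lower bound of the same kind. We do not claim that Proposition \ref{lower} improves on these in any given dimension. Our contribution is the upper bound, which shows that the Brown--Peterson obstructions are asymptotically the only ones.

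Our results are asymptotic, and they do not give the exact value of $\TC(L_m^{2n+1})$. The error terms depend on the function $\phi$, for which we use no explicit estimate. We have not proved the analogue of Theorem \ref{alln} for $m=p^r$ with $r>1$.
\end{remark}

\section*{Appendix: Carries and binomial coefficients}

\begin{lemma}\label{carries}
{\rm(a)} For $0\le c\le2n$,
$$s(n,c)=\#\{j\ge1:\fl{c/p^j}>2\fl{n/p^j}\}.$$
In particular, rounding $c$ down to a multiple of $p^i$ lowers $s(n,c)$ by at most $i$.

{\rm(b)} Suppose that $p^\mu\le2n$, that $2|n'-n|<p^\mu$, that $|c'-2n|<p^\mu$, and that $c'\le2n'$. Then $|s(n',c')-\alpha_p(n)|\le\mu+\rho_p(n)$.

{\rm(c)} For almost all $n$ we have $\alpha_p(n)=(\frac12+o(1))\log_pn$ and $\rho_p(n)=o(\log n)$.
\end{lemma}

\begin{proof}
(a) By Legendre's formula,
$$\nu\binom ck=\sum_{j\ge1}\big(\fl{c/p^j}-\fl{k/p^j}-\fl{(c-k)/p^j}\big).$$
Each term is $0$ or $1$. If $k,c-k\le n$, the $j$-th term is at least $\fl{c/p^j}-2\fl{n/p^j}$. This gives one inequality. For the other we may assume $c>n$. Choose $k\in[c-n,n]$ with $\nu(k)$ maximal. The terms with $j\le\nu(k)$ vanish. For $j>\nu(k)$ the interval contains no multiple of $p^j$, so the $j$-th term equals $\fl{c/p^j}-2\fl{n/p^j}$.

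(b) Suppose a multiple of $p^j$, with $j>\mu$, lies at distance less than $p^\mu$ from $2n$. Then the digits of $2n$ in positions $\mu,\dots,j-1$ are all $0$ or all $p-1$, so $j\le\mu+\rho_p(n)$. For larger $j$ we therefore have $\fl{c'/p^j}=\fl{2n/p^j}$ and $\fl{n'/p^j}=\fl{n/p^j}$. Now apply (a).

(c) The number $\alpha_p(n)$ counts the $j\ge1$ for which the fractional part of $n/p^j$ is at least $\frac12$. Let $n$ be uniformly distributed in $[0,p^k)$. For $j\le k$ these events have probability $\frac12+O(p^{-j})$ and covariances $O(p^{-|j-j'|})$. Chebyshev's inequality gives the first assertion. A run of length $\varepsilon k$ occurs with probability $O(kp^{-\varepsilon k})$, which gives the second.
\end{proof}

The termwise integration in the next proof is a device from Kedlaya \cite{Ked}.

\begin{lemma}\label{window}
Let $w=1+x+\dots+x^{p-2}$, let $A\ge1$ and $c\ge0$, and put $\lambda=\fl{\log_pA}$. Suppose the coefficients of $x^{i-p+2},\dots,x^i$ in $(1-x)^cw^A$ are divisible by $p^t$. Then $\nu\binom c{i-j}\ge t-\lambda$ for $0\le j\le(p-2)(A+1)$.
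\end{lemma}

\begin{proof}
For $p=2$ there is nothing to prove. For $F\in\Z_p[x]$ put
$$\mathcal DF=x^{i+1}(1-x)^{-c}\,\frac d{dx}\big(x^{-i}(1-x)^{c+1}F\big).$$
This is a polynomial of degree at most $\deg F+1$.

The roots $\zeta$ of $w$ lie in $\Z_p$ and are distinct modulo $p$, and $\zeta$ and $1-\zeta$ are units. Expand $p^\lambda x^{j-i-1}(1-x)^c$ in powers of $x-\zeta$ and integrate its first $A$ terms. Only the denominators $1,\dots,A$ occur, so the result has coefficients in $\Z_p$. This solves $\mathcal DF\equiv p^\lambda x^j$ modulo $(x-\zeta)^A$, with $F$ prescribed modulo $(x-\zeta)^{A+1}$.

By the Chinese remainder theorem there is therefore an $F\in\Z_p[x]$ of degree less than $(p-2)(A+1)$ such that
$$p^\lambda x^j=\mathcal DF+w^AW,\qquad W\in\Z_p[x],\quad\deg W\le p-2.$$
Multiply by $x^{-i-1}(1-x)^c$ and take residues at $0$. The derivative has residue zero. So $\pm p^\lambda\binom c{i-j}$ is the coefficient of $x^i$ in $(1-x)^cw^AW$, which is divisible by $p^t$.
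\end{proof}

\end{document}
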